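# Fibred cones in dimensions four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed orientable smooth 4-manifold the classes of the fibrations over the circle are shown to be the integral points of finitely many rational polyhedral cones, determined by Novikov homology and any one fibration in each. This extends Thurston's theorem on fibred faces by one dimension. In dimension 5 it fails even for the fundamental group $\mathbb Z^2$: there can be infinitely many fibred cones, and the shape of the fibred cones of one explicit manifold is equivalent to the 11/8 conjecture.

## Introduction

Let $M$ be a closed connected orientable smooth $m$-manifold with fundamental group $G$. A non-zero class $\xi\in H^1(M;\mathbb Q)$ is *fibred* if a positive multiple is induced by a smooth fibre bundle $M\to S^1$. Equivalently, $\xi$ contains a closed 1-form without zeros, which is an open condition. The Novikov complex of a fibration has no generators, so a fibred class satisfies
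$$H_*(M;\Lambda_\xi)~=~0~.$$
Here the *Novikov ring* $\Lambda_\xi$ consists of the formal sums $\sum_{g\in G}n_gg$ $(n_g\in\mathbb Z)$ which for each $c$ have only finitely many terms with $\xi(g)\le c$.

For $m=3$ and $m\ge6$ the fibred classes are understood. For irreducible 3-manifolds they are detected by the fundamental group (Stallings [St]), and they are the rational points of finitely many open rational polyhedral cones (Thurston [T]). For $m\ge 6$ they are detected by Novikov homology, a finite presentation condition and a Whitehead torsion (Farrell [Fa], Latour [La]). If $G$ is free abelian the answer is again polyhedral, by Bieri and Groves [BG]. Polyhedrality is not a formal property of Novikov homology, as the examples of Bieri, Neumann and Strebel [BNS] show.

For $m=4,5$ there is no Whitney trick in a fibre, and Farrell's theorem fails (Weinberger [We]). In dimension 4 there are fibration theorems up to homotopy or topological $s$-cobordism (Hillman [H]). In dimension 5 the case $G=\mathbb Z$ is treated by Kreck and Su [KSu]. This paper is concerned with the way in which smooth fibring varies with $\xi$ in these two dimensions.

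For a finite connected complex $X$ write
$$\Sigma(X)~=~\{\xi\in H^1(X;\mathbb R)\setminus\{0\}\mid H_1(X;\Lambda_\xi)=0\}~,\qquad \mathcal N(X)~=~\Sigma(X)\cap-\Sigma(X)~.$$
These are open cones which depend only on $\pi_1(X)$, and every fibred class of $M$ lies in $\mathcal N(M)$. A subset of $H^1(X;\mathbb R)$ is *polyhedral* if it is a finite union of sets, each defined by finitely many homogeneous linear equations and strict inequalities with rational coefficients.

**Continuation Theorem 5.1** *Let $M$ be a closed connected orientable smooth 4-manifold. If a component of $\mathcal N(M)$ contains a fibred class, then every rational class in that component is fibred.*

Such a component will be called a *fibred cone*. It need not be convex, as is seen for $M=T^4$.

**Polyhedron Theorem 5.2** *A closed connected orientable smooth 4-manifold has only finitely many fibred cones, and each of them is polyhedral.*

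If some fibre is irreducible then every component of $\mathcal N(M)$ is a fibred cone (Theorem 4.1). For reducible fibres this is not decided here; see Remark 5.3.

In dimension 5 neither continuation nor finiteness holds, even if all the Novikov homology groups are required to vanish. In §6 we construct closed orientable smooth 5-manifolds $M_{odd}$, $M_{spin}$ with fundamental group $\mathbb Z^2$. In both cases a primitive class $(a,b)$ is induced by a topological fibre bundle if and only if $ab\ne0$.

**Infinite Fan Theorem 6.4** *A primitive class $(a,b)$ of $M_{odd}$ is fibred if and only if $a\neq0$ and $|b|\ge2$. The set of classes of closed 1-forms without zeros on $M_{odd}$ has infinitely many components.*

Thus for orientable manifolds with free abelian fundamental group, 5 is the only dimension in which the fibred classes can fail to be polyhedral.

Recall the 11/8 conjecture: a closed simply connected smooth spin 4-manifold has $b_2\ge\frac{11}8|\sigma|$, with $\sigma$ the signature.

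**Slope Theorem 6.5** *A primitive class $(a,b)$ of $M_{spin}$ is fibred if $|b|>3|a|>0$, and is not fibred if $|b|\le2|a|$. The fibred classes are exactly those with $|b|>3|a|>0$ if and only if the 11/8 conjecture is true.*

The starting point is Ranicki's description [R] of the Novikov complex. There the flow lines which cross a fundamental domain contribute a matrix $1-zh_D$, invertible over the Novikov ring. We represent the monodromy of a 4-manifold by a matrix of this type, chosen so that it remains invertible across a whole component of $\mathcal N(M)$, and then realize the inversion by handle moves.

The closest earlier work is group-theoretic. Dowdall, Kapovich and Leininger [DKL] proved that for an expanding irreducible train track representative of a free group automorphism, the sections of the suspension semiflow fill a component of $\Sigma$. Cashen and Levitt [CL] computed $\Sigma$ in the case of polynomial growth. Kielak [Ki] proved that $\Sigma$ is polyhedral for free-by-cyclic groups. We use relative versions of these ideas.

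The paper is organized as follows. §1 contains the algebra of Novikov homology. §2 relates deformations of 2-complexes to fibrations of 4-manifolds. §3 constructs the matrices just mentioned. §4 deals with irreducible fibres, and the Continuation and Polyhedron Theorems are proved in §5. The 5-dimensional theorems are proved in §6, which is independent of §§1–5.

We finish the Introduction by outlining the proof of 5.1 when $M$ has a fibration with fibre $\#_r\,S^1\times S^2$. The monodromy extends over $\natural_r\,S^1\times D^3$. Hence $M=\partial V$, with $V$ a 5-dimensional thickening of the mapping torus $X$ of a map of a graph. Train tracks give a model of $X$ with cellular differential $1-J$, relative to some circles, tori and Klein bottles. A class $\xi\in\Sigma(X)$ which is non-negative on the cycles of $J$ turns out to be positive on them, so positivity persists throughout a component. For a positive class in $\mathcal N(M)$ the complex $X$ can be deformed to the mapping torus of a homotopy equivalence of another graph. The deformation uses only cells of dimension $\le 2$, and homotopic circles in a 4-manifold are isotopic. So the deformation is realized by handle moves in $V$, and $\partial V$ fibres in the new class.

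## 1. Novikov homology

By a theorem of Sikorav [Si], $\Sigma(X)$ is the cone on the invariant of [BNS] of $G=\pi_1(X)$. We also write it as $\Sigma(G)$. The following properties are standard: see [BNS] and [Str] for (i)–(iv), [CL, §2] for (v), and [BNS], [St], [T] for (vi).

**Proposition 1.1** (i) *Let $\bar\xi:\widetilde X\to\mathbb R$ be continuous, with $\bar\xi(gx)=\xi(g)+\bar\xi(x)$. If $\xi\in\Sigma(X)$, then for each $c$ there is $c'$ such that any two points with $\bar\xi\ge c'$ are joined by a path with $\bar\xi\ge c$.*

(ii) *A rational class $\xi\neq0$ lies in $\mathcal N(X)$ if and only if its kernel is finitely generated.*

(iii) *Membership of $\Sigma$ is unchanged by restriction to a subgroup of finite index, and by passage to the quotient by a finitely generated normal subgroup on which $\xi$ vanishes.*

(iv) *If $\xi$ is non-zero on the centre of $G$, or if $G$ is virtually polycyclic and $\xi\neq0$, then $\xi\in\Sigma(G)$.*

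(v) *Let $G$ act minimally on a tree with no fixed point or end. Every $\xi\in\Sigma(G)$ is non-zero on each edge stabilizer. If the edge stabilizers are polycyclic and $\xi$ is non-zero on them, then $\xi\in\Sigma(G)$ if and only if $\xi|G_v\in\Sigma(G_v)$ for each vertex stabilizer $G_v$.*

(vi) *If $N$ is a compact orientable irreducible 3-manifold then $\mathcal N(N)$ is polyhedral, and its rational points are fibred.* ∎

**Proposition 1.2** *Let $Q\subset X$ be a connected subcomplex with $\pi_1(Q)\to G$ injective, and let $\Lambda_\xi$ be the Novikov ring of $G$. Then $H_0(Q;\Lambda_\xi)=0$ if and only if $\xi|Q\ne0$. In that case $H_1(Q;\Lambda_\xi)=0$ if and only if $\xi|Q\in\Sigma(Q)$.*

*Proof.* Let $\Lambda'$ be the Novikov ring of $\pi_1(Q)$, which is the group ring if $\xi|Q=0$. It is a direct summand of $\Lambda_\xi$ as a $\mathbb Z[\pi_1(Q)]$-bimodule, so $H_i(Q;\Lambda')$ is a summand of $H_i(Q;\Lambda_\xi)$. Conversely, if $H_i(Q;\Lambda')=0$ for $i\le k$ there is a chain contraction over $\Lambda'$ in degrees $\le k$, which induces one over $\Lambda_\xi$. Finally, $H_0(Q;\Lambda')=0$ exactly when $\xi|Q\ne0$. ∎

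The next result is a variant of an argument of Kielak [Ki]. It uses the theorem of Jaikin-Zapirain and López-Álvarez [JL] that the integral group ring of a locally indicable group embeds in a division ring.

**Proposition 1.3** *Let $G$ be finitely generated, with a locally indicable subgroup of finite index. Let $A$ be a square matrix over $\mathbb Z[G]$.*

(i) *If $A$ is invertible over $\Lambda_\varphi$ for some $\varphi$, then $A$ is injective over $\Lambda_\xi$ for every $\xi$.*

(ii) *The set of $\xi\ne0$ for which $A$ is invertible over $\Lambda_\xi$ is polyhedral.*

*Proof.* The ring $\Lambda_\xi$ is free over the Novikov ring of a subgroup of finite index, on a set of coset representatives. Replacing $A$ by a larger square matrix, we may therefore assume that $\mathbb Z[G]$ lies in a division ring $\mathcal D$.

For a rational subspace $L\subset H^1(G;\mathbb R)$ let $\Gamma$ be the quotient of $G$ by the common kernel of the classes in $L$. It is free abelian, so $\mathcal D[\Gamma]$ is an Ore domain; let $\mathcal D(\Gamma)$ be its division ring of fractions. The rule $g\mapsto g\cdot[g]$ embeds $\mathbb Z[G]$ in $\mathcal D[\Gamma]$. For $\xi\in L$ it also embeds $\Lambda_\xi$ in the Novikov completion $\mathcal D[\Gamma]_\xi$. The latter lies in the Malcev–Neumann division ring of any ordering of $\Gamma$ which refines $\xi$, and this division ring contains $\mathcal D(\Gamma)$. Thus if $A$ is invertible over $\Lambda_\xi$ for some $\xi\in L$, it is invertible over $\mathcal D(\Gamma)$, and hence over all the Malcev–Neumann rings. Taking $L=H^1(G;\mathbb R)$ gives (i).

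For (ii) we show by induction on $\dim L$ that the set meets $L$ in a polyhedral set. We may suppose $A$ invertible over $\mathcal D(\Gamma)$, and write $A^{-1}=Bd^{-1}$ with $B$ a matrix over $\mathcal D[\Gamma]$ and $0\ne d\in\mathcal D[\Gamma]$. Remove finitely many rational hyperplanes from $L$, so that each remaining $\xi$ is non-zero and takes distinct values on the support of $d$.

On each of the resulting chambers $d$ has a fixed lowest term. The geometric series for $d^{-1}$ then gives a single formal series $\sum_\gamma B_\gamma\gamma$ which is the inverse of $A$ over $\mathcal D[\Gamma]_\xi$ for all $\xi$ in the chamber. It has entries in $\Lambda_\xi$ if and only if the entries of each $B_\gamma$ are integral combinations of elements of $G$ mapping to $\gamma$. This condition does not involve $\xi$. Now apply the inductive hypothesis to the hyperplanes. ∎

## 2. Mapping tori and their thickenings

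In this section the fibring of a 4-manifold is reduced to a problem about 2-complexes.

**Definition 2.1** (i) A *relative graph* on a finite complex $Z$ is obtained from $Z$ by adjoining finitely many vertices and edges. We allow $Z$ to be empty or disconnected.

(ii) A *2-complex on $P$* is obtained from $P$ by attaching finitely many cells of dimension $\le2$. Write $X\approx X'$ if two such complexes are related by a finite sequence of the following moves: changing the attaching map of a cell by a homotopy, which may pass over the other cells of the same dimension; and introducing or removing a cancelling pair of cells of dimensions $(0,1)$ or $(1,2)$. ∎

The mapping torus of $g:K\to K$ is $T(g)=K\times[0,1]/(x,1)\sim(g(x),0)$. Its *class* is the one induced by the projection to $S^1$. If $K$ is a relative graph on $Z$ and $g$ extends a homeomorphism $\psi$ of $Z$, then $T(g)$ is a 2-complex on $T(\psi)$.

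Subdivision of cells, and a homotopy of $g$ rel $Z$, do not change $T(g)$ up to $\approx$. For maps $p:K\to K'$ and $q:K'\to K$ of relative graphs which extend homeomorphisms of $Z$ we have
$$T(qp)~\approx~T(pq)~.\tag{$*$}$$
Indeed, both sides are obtained from the union of the mapping cylinders of $p$ and $q$, by cancelling the cells of one cylinder against the cells of its source.

Let $Y_0$ be a closed oriented 3-manifold, possibly empty or disconnected. A *compression body* on $Y_0$ is a connected oriented 4-manifold $B$ obtained from $Y_0\times I$ by adding 0-handles, and 1-handles attached away from $Y_0\times0$. Its spine is a relative graph on $Y_0$, and $\partial B=Y_0\sqcup\partial_+B$.

A closed connected oriented 3-manifold $Y$ is $\partial_+B$ for a compression body on the union $Y_0$ of its irreducible summands other than $S^3$. Every orientation-preserving diffeomorphism $f$ of $Y$ extends to a diffeomorphism $F$ of $B$ (Laudenbach and Poénaru [LP] for $Y_0=\emptyset$; see Oertel [O] in general). The reason is that the mapping class group of $Y$ is generated by diffeomorphisms of summands, interchanges, spins, slides and sphere twists [Mc], all of which extend.

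For $M=T(f)$ we thus have a 5-manifold
$$V~=~T(F)~,\qquad\partial V~=~M_0\sqcup M~,\qquad M_0~=~T(F|Y_0)~.$$
It is obtained from $M_0\times I$ by adding handles of index $\le2$. Its spine is the 2-complex $X=T(g)$ on $M_0$, where $g$ is the map induced by $F$ on the spine of $B$. The dual handles have index $\ge3$, so $\pi_1(M)=\pi_1(V)=\pi_1(X)$.

The method of the next proof goes back to Andrews and Curtis [AC].

**Proposition 2.2** *Suppose that $M_0=T(\psi')$ for a diffeomorphism $\psi'$ of a closed 3-manifold $Y_0'$. Suppose that $X\approx T(g')$, where $g'$ is a self-map of a connected relative graph $K'$ on $Y'_0$ which extends $\psi'$ and induces an isomorphism of $\pi_1$. Then the class of $T(g')$ is a fibred class of $M$.*

*Proof.* The outer boundary of a connected 5-dimensional handlebody on $M_0$ with handles of index $\le2$ is a 4-manifold with the same fundamental group as the spine. Homotopic systems of circles in it are isotopic. Hence the moves of 2.1 are realized by handle moves, and $V$ has a handle decomposition on $M_0$ with spine $T(g')$.

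Orient $Y'_0$ as a fibre of $M_0\subset\partial V$, and let $B'$ be the compression body on $Y'_0$ with spine $K'$. Factor $g'$ as a homeomorphism $K'\to K''$ extending $\psi'$, followed by a map $K''\to K'$ which is the identity on $Y_0'$. The second map is a $\pi_1$-isomorphism. By Stallings folding it is homotopic rel $Y'_0$ to a composite of subdivisions, edge contractions, and slides of ends of edges along $Y'_0$ or over other edges. All of these are realized by handle moves. So $g'$ is induced by an orientation-preserving diffeomorphism $F'$ of $B'$ extending $\psi'$.

The handlebodies $V$ and $T(F')$ have the same spine, and both are oriented compatibly with $M_0$. We can therefore identify their 0- and 1-handles, and then the attaching circles of their 2-handles. Each circle has two framings. The framing of the handle corresponding to $e\times[0,1]$, for an edge $e$ of $K'$, is changed by preceding $F'$ with the twist of the 1-handle $e\times D^3$ given by the generator of $\pi_1(SO(3))$. The other framings are unaffected. So we may choose $F'$ with $V\cong T(F')$, and then $M\cong T(F'|\partial_+B')$. ∎

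The maps produced in §3 need not be $\pi_1$-isomorphisms. This is remedied as follows.

**Proposition 2.3** *Let $K$ be a connected relative graph on $Z$, where the components of $Z$ have non-trivial residually finite fundamental groups. Let $g:K\to K$ extend a homeomorphism $\psi$ of $Z$, and suppose that the class of $T(g)$ has finitely generated kernel. Then $T(g)\approx T(g')$, with the same class, for a $\pi_1$-isomorphism $g'$ of a connected relative graph on $Z$ which extends $\psi$.*

*Proof.* The group $A=\pi_1(K)$ is the free product of a free group and the groups $A_i$ of the components of $Z$, so it is residually finite. Let $\alpha:A\to A$ be induced by $g$. It maps each conjugate of $A_i$ isomorphically onto a conjugate of $A_{s(i)}$, for a permutation $s$.

Call a subgroup $H\subset A$ *saturated* if for each $i$ it contains a conjugate $A_i'$ of $A_i$ such that
$$1\ne a\in A'_i~,~~yay^{-1}\in H\quad\Longrightarrow\quad y\in H~.$$
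The condition then holds for every conjugate of $A_i$ contained in $H$. By the Kurosh theorem, a saturated subgroup is the free product of a free group and one conjugate of each $A_i$. Free factors are malnormal, so any finite subset of $H$ lies in a finitely generated saturated subgroup of $H$.

Suppose that $H$ is finitely generated and saturated, and contains $\alpha(A)$. In the cover of $K$ corresponding to $H$, each component of $Z$ has exactly one lift which is not simply connected, and this lift is a homeomorphic copy. Choose a connected relative graph $K_H$ on $Z$, with a $\pi_1$-isomorphism to the cover extending these lifts. Let $q:K_H\to K$ be the composite with the projection. The map $g$ lifts to the cover, taking $Z$ to the preferred lifts. Since $K\setminus Z$ consists of vertices and edges, $g\simeq qp$ rel $Z$ for some $p:K\to K_H$. By $(*)$ we may replace $(A,\alpha)$ by $(H,\alpha|H)$.

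The kernel of the class is the direct limit of $A\xrightarrow{\alpha}A\xrightarrow{\alpha}\cdots$. It is finitely generated, so one of the terms maps onto it. The shift is an automorphism of the limit, so every term maps onto it. Applying this to a finite set of generators of the second term gives
$$\alpha^n(A)~=~\alpha^{n+1}(A)~=~H$$
for some $n\ge0$. The group $H$ is finitely generated and residually finite, hence Hopfian. So $\alpha|H$ is an automorphism, and $r=(\alpha|H)^{-n}\alpha^n$ is a retraction of $A$ onto $H$.

It follows that $H$ is saturated. It contains a conjugate $A'_i$ of each $A_i$. If $yay^{-1}\in H$ with $1\neq a\in A'_i$, then $y^{-1}r(y)$ centralizes $a$, and so lies in $A_i'\subset H$.

If $n=0$ we are finished. Otherwise $L=(\alpha^{n-1})^{-1}(H)$ is saturated and contains $\alpha(A)$. Choose a finitely generated saturated subgroup $H_1$ with $\alpha(A)\subset H_1\subset L$. Then $\alpha^{n-1}(H_1)=H=\alpha^n(H_1)$. Replace $A$ by $H_1$, and use induction on $n$. ∎

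## 3. Markov complexes

We now introduce a class of 2-complexes in which cross-sections can be read off from finitely many linear inequalities.

**Definition 3.1** A *Markov complex* on $Q$ is a connected complex $X$ obtained by attaching edges $x_1,\dots,x_n$ to $Q$, and then 2-cells along loops $x_jw_j^{-1}$ $(1\le j\le n)$. Here $w_j$ is a given path with the same ends as $x_j$, made up of edges $x_l^{\pm1}$ and paths in $Q$.

Choose lifts $\tilde x_j\subset\widetilde X$, and lift $w_j$ to a path with the same ends as $\tilde x_j$. Each passage of this path through a translate $\gamma\tilde x_l$ is an *arrow* $j\to l$ with *label* $\gamma\in\pi_1(X)$. A *cycle* is a closed directed path of arrows. Its class in $H_1(X)$ is the sum of the labels. ∎

A class $\xi$ is non-negative, or positive, on all cycles if it is so on the finitely many simple ones. In the non-negative case there are numbers $h_j$ with
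$$\xi(\gamma)+h_l~\ge~h_j\qquad\text{for every arrow } j\to l \text{ with label }\gamma~.$$
For example, let $h_j$ be the least total value of $\xi$ on a directed path from $j$, possibly empty. In the positive case the inequalities can be made strict, by first subtracting a small constant from the value of each arrow. We call $\ell(\gamma\tilde x_j)=\xi(\gamma)+h_j$ the *level* of the edge $\gamma\tilde x_j$.

The differential of $C(\widetilde X,\widetilde Q)$ is $1-J$, where the entries of $J$ are signed sums of labels. If $\xi$ is positive on all cycles then $\sum_kJ^k$ converges over $\Lambda_\xi$, so that
$$H_*(X,Q;\Lambda_\xi)~=~0~.\tag{$**$}$$

**Proposition 3.2** *Let $X$ be a Markov complex on $Q$, and let $\xi$ be a primitive integral class which is positive on all cycles. Suppose that $Q=T(\psi)$, with class $\xi|Q$, for a homeomorphism $\psi:Z\to Z$. Then $X\approx T(g)$, with class $\xi$, for a self-map $g$ of a connected relative graph on $Z$ which extends $\psi$.*

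*Proof.* We work equivariantly in the infinite cyclic cover $\overline X$, in which the preimage of $Q$ is $Z\times\mathbb R$. Let $z$ be the covering translation with $\xi(z)=1$. Choose levels with strict inequalities, and lifts $\bar x_j$ with $0\le h_j<1$.

If $z^k\bar x_l$ occurs in $\bar w_j$ then $k+h_l>h_j$. So either $k\ge1$, or $k=0$ and $h_l>h_j$. Take the indices $j$ in order of decreasing $h_j$. Sliding the $j$th 2-cell over the $l$th, replace each occurrence of $\bar x_l$ in $\bar w_j$ by the path $\bar w_l$, already modified. At the end only translates $z^k\bar x_l$ with $1\le k\le d$ occur, for some $d$.

Put $y_{l,0}=\bar x_l$. For $0<k<d$ introduce an orbit of edges $y_{l,k}$, with the same ends as $z^k\bar x_l$, together with a cancelling orbit of 2-cells expressing $y_{l,k}=zy_{l,k-1}$. Slide over the new 2-cells to replace each $z^k\bar x_l$ in $\bar w_j$ by $zy_{l,k-1}$.

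There is now one orbit of 2-cells for each $y=y_{l,k}$, and it expresses a relation $y=zW_y$. Here $W_y$ is made up of the edges $y_{l,k}$ and paths in $Z\times\mathbb R$. Slide the ends of the edges $y_{l,k}$ into $Z\times0$, and project the paths into $Z\times0$. Let $K$ be the union of $Z\times0$ and these edges. Define $g$ by $g|Z=\psi$ and $g(y)=W_y$. The complex has become $T(g)$.

Every component of $K$ meets $Z$, so $g$ is surjective on $\pi_0(K)$, and hence bijective. Thus $\pi_0(K)=\pi_0(\overline X)$, and $K$ is connected. ∎

A *free factor system* of a group $\nu$ is the set of conjugacy classes of the non-trivial factors $A_j$ in a decomposition $\nu=A_1*\dots*A_s*F$, with $F$ free. It is *proper* unless it consists of $\nu$ alone.

We need the train track theorem of Bestvina and Handel, in the form extended to free products by Collins and Turner [CT], Francaviglia and Martino [FM] and Lyman [Ly]. Let $\nu$ be finitely generated, and let $\mathcal A$ be maximal among the proper free factor systems invariant under an automorphism $\alpha$. Then there is a minimal cocompact $\nu$-tree $T$ with trivial edge stabilizers, whose non-trivial vertex stabilizers are the groups in $\mathcal A$. There is also a map $t:T\to T$, taking vertices to vertices and satisfying $t(\gamma x)=\alpha(\gamma)t(x)$, such that:

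- for every edge $e$ and $k\ge1$ the path $t^k(e)$ is a non-trivial embedded edge path;
- the transition matrix of $t$ on the orbits of edges is irreducible.

**Proposition 3.3** *Let $K$ be a connected relative graph on $Z$, where no component of $Z$ is simply connected. Let $g:K\to K$ be a $\pi_1$-isomorphism extending a homeomorphism $\psi$ of $Z$, and let $\varphi$ be the class of $T(g)$. Then $T(g)\approx X$ for a Markov complex $X$ on $Q$ such that:*

(i) *$Q$ is the disjoint union of $T(\psi)$ and some circles, tori and Klein bottles, and its components are $\pi_1$-injective in $X$;*

(ii) *$\varphi$ is positive on all cycles;*

(iii) *if $\xi\in\Sigma(X)$ is non-negative on all cycles, it is positive on all cycles.*

*Proof.* Write $\nu=\pi_1(K)$ and $G=\pi_1(T(g))$. The group $\nu$ is the free product of the groups of the components of $Z$ and a free group of rank $r$. We use induction on $r+|\pi_0(Z)|$. If this is at most 1 then $T(g)$ deforms to a circle, a torus, a Klein bottle or $T(\psi)$, and we take $Q=X$.

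*The construction.* Otherwise choose a maximal proper invariant free factor system $\mathcal A=\{[A_j]\}$ such that the group of each component of $Z$ is conjugate into some $A_j$. Take $T$ and $t$ as above. By the Kurosh theorem there is a relative graph $K_1$ on $Z$ with one component for each $A_j$, having that fundamental group. Replace $K$, by a homotopy equivalence rel $Z$, with the union of $K_1$, the edges of $T/\nu$, and the vertices of $T/\nu$ with trivial stabilizer.

The lifting argument in the proof of 2.3 makes $g(K_1)\subset K_1$ after a homotopy rel $Z$. A further homotopy rel $K_1$ makes $g$ cover $t$, since the two maps already agree on the vertices with non-trivial stabilizer.

Let $X_1$ be the union of $T(g|K_1)$ and the circles traced out by the periodic vertices outside $K_1$. Its components are $\pi_1$-injective. Contract the edges traced out by the other vertices outside $K_1$. Then $T(g)$ becomes a Markov complex on $X_1$. Its edges, which we call the *top* edges, are those of $T/\nu$. Its arrows are given by $t$, and $\varphi$ has the value 1 on each.

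Each component of $T(g|K_1)$ deforms to the mapping torus of a first return map, to which the inductive hypothesis applies. Deform it to the Markov complex so obtained, and rewrite the attaching maps of the top cells. This gives $X$ and $Q$. No arrow leads from a lower edge to a top edge, so each cycle is a top cycle or lies in a lower complex. Properties (i) and (ii) follow.

For (iii) it is enough to show that $\xi$ is positive on the top cycles. For then $(**)$ and 1.2 show that $\xi$ restricts to an element of $\Sigma$ on each component of $X_1$, and induction applies. So suppose that $\xi$ vanishes on a top cycle. Then $\xi$ is not a multiple of $\varphi$, and so $\xi|\nu\ne0$.

*The case of a permutation matrix.* If the transition matrix is a permutation matrix, then $t$ is bijective on edges and is an automorphism of $T$. So $G$ acts on $T$, and $\xi$ vanishes on the stabilizer of an edge. There is no fixed end, because $\nu$ is not cyclic and has trivial edge stabilizers. This contradicts 1.1 (v).

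*The expanding case.* Otherwise the lengths of the paths $t^k(e)$ tend to infinity. The universal cover of $T(g)$ is a bi-infinite union of mapping cylinders. Collapsing the lifts of the components of $K_1$ in each layer gives copies $T_k$ of $T$ and maps $t:T_k\to T_{k+1}$ $(k\in\mathbb Z)$. These commute with the action of $G$ on $\bigsqcup_kT_k$. Assign levels to the edges of the trees, so that each edge in $t(e)$ has level at least $\ell(e)$.

Going repeatedly round the cycle on which $\xi$ vanishes gives edges $e_k\subset T_k$ $(k\ge0)$ of the same level $\ell_0$, with $e_{k+1}\subset t(e_k)$. Orient them compatibly. For a vertex $v\in T_j$ and $k\ge\max(j,0)$, let $u_k(v)$ be 0 or 1 according as $t^{k-j}(v)$ lies on the initial or the terminal side of $e_k$.

We claim that $u(v)=\lim_ku_k(v)$ exists. Let $y$ be an edge of $T_j$. If $t^{k-j}(y)$ passes through $e_k$ for some $k$, it does so for all larger $k$, exactly once and always in the same direction. Otherwise $u_k$ has equal values at the ends of $y$ for all $k$. Also, for $j\ge 0$ every $u_k$ vanishes at the initial vertex of $e_j$. As $T_j$ is connected the limit exists for $j\geq 0$, and hence for all $j$.

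The function $u$ satisfies $u(t(v))=u(v)$, and it takes different values at the ends of an edge $y$ only if $\ell(y)\le\ell_0$. The level of an edge differs by a bounded amount from the values of $\bar\xi$ on it. By 1.1 (i), $u$ therefore has one and the same value at the ends of all edges of sufficiently high level. We shall contradict this.

Say that an edge $y$ has *type* $\epsilon\in\{0,1\}$ if $u=\epsilon$ at every vertex of every $t^k(y)$, $k\geq 0$. The edges in $t(y)$ inherit the type of $y$, and every edge of level $>\ell_0$ has a type. By irreducibility and expansion, some iterate of an edge passes through three edges of the $G$-orbit of $e_0$. Translating, we find that some iterate of an edge contains a subpath $c_0e_0c_1$ with $c_0,c_1$ edges. All iterates of this subpath are embedded, so $c_\epsilon$ has type $\epsilon$.

If $\xi$ is positive on some top cycle, then by irreducibility the iterates of $c_\epsilon$ contain edges of arbitrarily high level. Both types thus occur at arbitrarily high levels.

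Suppose instead that $\xi$ vanishes on all top cycles. Every top arrow lies on a cycle, so the edges of $t(e)$ all have level $\ell(e)$. In particular $\ell(c_\epsilon)=\ell_0$. Since $\xi|\nu\ne0$, there are edges $y,y'$ of $T_0$ with a common vertex and $\delta=\ell(y')-\ell(y)>0$. Let $c$ be any edge of type $\epsilon$ and level $\ge\ell_0$. Some iterate of $c$ contains a translate $\gamma y$. The adjacent edge $\gamma y'$ has level $\ell(c)+\delta>\ell_0$, so it has a type, which must be $\epsilon$. Repeating this step, we again find both types at arbitrarily high levels. ∎

## 4. Irreducible fibres

The manifold $M_0$ of §2 has irreducible fibres. This case is handled by geometrization. We use the standard descriptions of diffeomorphisms of geometric 3-manifolds up to isotopy, for which see [B].

**Theorem 4.1** *Let $M=T(f)$ for an orientation-preserving diffeomorphism $f$ of a closed connected orientable irreducible 3-manifold $Y$. Then $\mathcal N(M)$ is polyhedral, and all its rational points are fibred.*

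*Proof.* If $\pi_1(Y)$ is finite then $b_1(M)=1$, and there is nothing to prove.

If $Y$ is Euclidean or a Nil manifold we may take $f$ to be affine. Each class in $H^1(Y;\mathbb R)$ contains a unique closed form which lifts to a left-invariant form. For $\xi\in H^1(M;\mathbb R)$ the form $\omega$ representing $\xi|Y$ is therefore $f$-invariant. So $\xi$ is represented by $\omega+c\,d\theta$, with $\theta$ the projection to $S^1$. This has no zeros unless $\xi=0$. The same argument shows that every non-zero class on a $T^2$-bundle over $S^1$ contains a closed form without zeros.

In the remaining cases $Y$ is cut by a canonical, possibly empty, family of tori into hyperbolic and Seifert pieces, or else is a Sol manifold, which we leave uncut. Isotope $f$ to preserve the tori. On each piece the first return map is isotopic to one of finite order (hyperbolic and Sol; see [Z] for the latter), or to one which preserves a Seifert fibration.

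The tori trace out $T^2$-bundles over $S^1$ in $M$. So $M$ is a union of *blocks* of two kinds: the tubular neighbourhoods of these hypersurfaces, and the mapping tori of the first return maps. Call a closed form on a block *regular* if neither it nor its restriction to the boundary has a zero. We claim that for each block $W$ the set $\mathcal N(W)$ is polyhedral, and that its rational points contain regular forms. For the first kind this follows from the previous paragraph.

A block $W$ of the second kind has a finite regular cover $W'$ which is a principal circle bundle over a compact orientable aspherical 3-manifold $N$ with incompressible boundary. In the finite order case $W'$ is the product of the piece and a circle. In the Seifert case $N$ is a surface bundle over $S^1$, whose fibre covers the base orbifold of the piece. The covering group $\Delta$ preserves the circles, and using an invariant metric we may assume that it normalizes the circle action. Let $\xi'$ be the pullback to $W'$ of a non-zero class $\xi$ on $W$.

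Suppose that $\xi'$ is non-zero on the circles. Then $\xi\in\mathcal N(W)$, by 1.1 (iii) and (iv). Average a representative of $\xi'$ over the compact group generated by $\Delta$ and $S^1$. The result takes a non-zero constant value on the generating vector field of the action. So it descends to a regular form on $W$.

Otherwise $\xi'$ is the pullback of a $\Delta$-invariant class $\eta$ on $N$. By 1.1 (iii), $\xi\in\mathcal N(W)$ if and only if $\eta\in\mathcal N(N)$. Hence $\mathcal N(W)$ is polyhedral, by 1.1 (vi). If $\eta\in\mathcal N(N)$ is rational then $N$ fibres, and it remains to make the fibration $\Delta$-invariant (cf. [EL]).

If $\partial N\ne\emptyset$, pass to the double and adjoin the reflection to the group. An invariant form without zeros on the double restricts to a regular form on $N$. So assume that $N$ is closed, and take a least area surface $\Phi$ in the homotopy class of a fibre, for an invariant metric. Its translates are embedded, and are pairwise equal or disjoint [FHS]. They cut $N$ into copies of $\Phi\times I$. The stabilizer of each copy preserves both ends, because $\eta$ is invariant. By Meeks and Scott [MS, Theorem 8.1] it preserves a product structure. These product structures give an invariant fibration, and the claim is proved.

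If there is more than one block, 1.1 (v) applies to the dual tree. It shows that $\mathcal N(M)$ consists of the classes which are non-zero on each boundary component of each block, and restrict into $\mathcal N(W)$ for each block $W$. This is a polyhedral set.

For a rational point $\xi$ of it, choose regular forms on the blocks, and collars in which they are pulled back from the boundary. On a common boundary component the two forms are cohomologous and have no zeros, so they are isotopic [LB]. After an isotopy in the collars they fit together to a closed form without zeros on $M$. Its class differs from $\xi$ by a combination of classes dual to the boundary components. This is corrected by adding forms $\beta(s)\,ds$ supported in the collars, with $s$ the collar coordinate, and no zeros are created. ∎

## 5. Dimension four

We now combine the preceding sections. The notation $V$, $M_0$, $X$ is that of §2, and $M_i$ runs through the components of $M_0$.

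**Continuation Theorem 5.1** *Let $M$ be a closed connected orientable smooth 4-manifold. If a component of $\mathcal N(M)$ contains a fibred class, then every rational class in that component is fibred.*

*Proof.* Let $\varphi$ be a primitive fibred class, with $M=T(f)$ and $V=T(F)$. Apply 3.3 to the spine $X$, obtaining a Markov complex $X^+$ on $Q^+$. The manifold $V$ is also the mapping torus of $F^{-1}$, with class $-\varphi$. A second application of 3.3 gives a Markov complex $X^-$ on $Q^-$. Both $Q^+$ and $Q^-$ contain $M_0$ as a union of components. Put
$$U~=~\{\xi\in\mathcal N(M)\mid\xi\text{ is positive on the cycles of }X^+\text{ and negative on those of }X^-\}~.$$
This set contains $\varphi$ and is open. By 3.3 (iii) it is also closed in $\mathcal N(M)$. So it contains the component of $\varphi$, and it is enough to show that each primitive $\xi\in U$ is fibred.

By $(**)$ and 1.2, the class $\pm\xi$ restricts to an element of $\Sigma$ on each component of $Q^\pm$. In particular $\xi|M_i\in\mathcal N(M_i)$. By 4.1 we can write $M_0=T(\psi')$ with class $\xi|M_0$, for a diffeomorphism $\psi'$ of a closed 3-manifold $Y'_0$. The components of $Y'_0$ are not simply connected, because $\pi_1(M_i)\not\cong\mathbb Z$. Their fundamental groups are residually finite [AFW].

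The other components of $Q^+$ are circles, tori and Klein bottles on which $\xi\ne0$. They are mapping tori, with class $\xi$, of homeomorphisms of finite unions of points or circles. So 3.2 applies, and gives
$$X~\approx~X^+~\approx~T(g')$$
with class $\xi$. The domain of $g'$ is a connected relative graph on $Y_0'$, with the points and circles counted among its vertices and edges. The kernel of $\xi$ is finitely generated, by 1.1 (ii). By 2.3 we may take $g'$ to be a $\pi_1$-isomorphism, and then $\xi$ is fibred by 2.2. ∎

**Polyhedron Theorem 5.2** *A closed connected orientable smooth 4-manifold has only finitely many fibred cones, and each of them is polyhedral.*

*Proof.* We may suppose that there is a fibration. Fix one, with class $\varphi$ and connected fibre $Y$.

Each aspherical summand of $Y$ has a finite cover with $b_1>0$, by geometrization and Agol [A]. The fundamental group of such a cover is locally indicable [AFW]. So $\pi_1(Y)$ has a characteristic subgroup of finite index which is a free product of locally indicable groups. Local indicability is preserved by free products and extensions. Hence 1.3 applies to $G=\pi_1(M)$.

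Suppose first that $M_0\ne\emptyset$. Cancel the 0-cells of $X$ outside $M_0$. The chain complex of the pair $(X,M_0)$ over $\mathbb Z[G]$ is then a square matrix $A$. It is invertible over $\Lambda_\varphi$, since $(X,M_0)$ is a mapping torus. By 1.3 (i), $H_2(X,M_0;\Lambda_\xi)=0$ for every $\xi$. If $\xi$ is non-zero on each $M_i$ there is therefore an exact sequence
$$0\to H_1(M_0;\Lambda_\xi)\to H_1(X;\Lambda_\xi)\to\operatorname{coker}(A)\to0~.$$
By 1.2, such a class lies in $\mathcal N(M)$ if and only if $A$ is invertible over $\Lambda_{\xi}$ and $\Lambda_{-\xi}$, and $\xi|M_i\in\mathcal N(M_i)$ for all $i$. By 1.3 (ii) and 4.1 the open set
$$\mathcal N'~=~\{\xi\in\mathcal N(M)\mid\xi|M_i\ne0\text{ for all }i\}$$
is polyhedral. So it has finitely many components, each polyhedral.

No fibred class vanishes on an $M_i$. Otherwise $\pi_1(M_i)$ would embed in the fundamental group $\nu$ of a closed orientable 3-manifold. If the fibre of $M_i$ is aspherical this is impossible, because $\nu$ has virtual cohomological dimension $\le3$. If not, $\pi_1(M_i)$ is an infinite group with a non-trivial finite normal subgroup. This is also impossible, because a non-trivial finite subgroup of $\nu$ lies in a finite free factor, which contains its normalizer.

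A fibred cone is open and has all its rational points fibred, by 5.1. So it misses the rational subspaces $\{\xi|M_i=0\}$, and is a component of $\mathcal N'$.

If $M_0=\emptyset$, deform $X$ so that it has one vertex and $\varphi(x)\ne0$ for each edge $x$. The same argument, with the circle $x$ in place of $M_0$, shows that $\{\xi\in\mathcal N(M)\mid\xi(x)\ne0\}$ is polyhedral. These finitely many sets cover $\mathcal N(M)$. ∎

**Remark 5.3** Suppose that $M$ fibres with reducible fibre. The results above do not say whether every component of $\mathcal N(M)$ is a fibred cone. For the fibre $\#_r\,S^1\times S^2$ this would follow from 2.2, given the following case of the generalized Andrews–Curtis problem: every homotopy equivalence between mapping tori of homotopy equivalences of finite graphs is realized by the moves of 2.1. We have not been able to prove this.

## 6. Dimension five

In dimension 5 a topological fibre is a 4-manifold whose intersection form varies with the class. We use this to transfer the constraints of gauge theory to the set of fibred classes.

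Write $S=S^2\times S^2$. For a 4-manifold $N$, let $kN$ be the connected sum of $k$ copies, and let $N^\circ$ be the complement of an open ball.

**Definition 6.1** Let $E$ be a closed simply connected oriented topological 4-manifold with $H_2(E)\ne0$ and zero Kirby–Siebenmann invariant. Let $\rho$ be a diffeomorphism of $S$ which is the identity on a ball. By [KS] there is a smooth structure on $S^1\times E^\circ$ which is standard near the boundary; fix one.

In $T^2\times S^3$ take the disjoint circles
$$\gamma_1~=~S^1\times0\times p_1~,\qquad\gamma_2~=~0\times S^1\times p_2\qquad(p_1\ne p_2)~.$$
Define the closed smooth 5-manifold $M(E,\rho)$ by replacing tubular neighbourhoods of $\gamma_1$ and $\gamma_2$ with $S^1\times E^\circ$ and $T(\rho|S^\circ)$ respectively. Its fundamental group is $\mathbb Z^2$. Write $(a,b)$ for the class with value $a$ on $\gamma_1$ and $b$ on $\gamma_2$. ∎

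**Proposition 6.2** *A primitive class $(a,b)$ is induced by a topological fibre bundle $\theta:M(E,\rho)\to S^1$ if and only if $ab\ne0$. The fibre, suitably oriented, is*
$$S^1\times S^3~\#~|a|E~\#~|b|S~.$$

*Proof.* If $ab\ne0$, both circles are transverse to the fibres of $\theta=ax+by:T^2\times S^3\to S^1$. After an isotopy their normal discs lie in the fibres. Then $\theta$ extends over the new pieces as a bundle projection, with the stated fibre.

If $ab=0$, the infinite cyclic cover contains infinitely many copies of one of the new pieces. This piece has $H_2(-;\mathbb Z/2)\ne0$ and boundary $S^1\times S^3$. So the homology of the cover is not finitely generated. ∎

To smooth these bundles we use two theorems about closed simply connected smooth 4-manifolds.

- (Wall [W]) If $N$ has indefinite intersection form, every isometry of the form of $N\#S$ is induced by a diffeomorphism.
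- (Kreck [Kr]) Smooth $h$-cobordisms between two given such manifolds are classified, up to diffeomorphism rel boundary, by the induced isometries of the forms.

Together they show that for indefinite $N$ every smooth $h$-cobordism from $N\#S$ to itself is diffeomorphic to a product.

**Proposition 6.3** *Let $(a,b)$ be primitive, with $ab\ne0$, and let $1\le j\le|b|$. Suppose that there are smooth 4-manifolds $L$, $N_1$, $N_2$, homeomorphic respectively to*
$$E\,\#\,jS~,\qquad|a|E\,\#\,(|b|-1)S~,\qquad(|a|-1)E\,\#\,(|b|-j)S~,$$
*with $N_1$ indefinite and $N_1\#S$ diffeomorphic to $N_2\#L$, all as oriented manifolds. Then $(a,b)$ is a fibred class of $M(E,\rho)$.*

*Proof.* Use $\theta$ as the first coordinate to write $T^2\times S^3=S^1\times(S^1\times S^3)$. The link $\gamma_1\cup\gamma_2$ is a closed braid. That is, it is a loop of configurations of $|a|$ points of type $E$ and $|b|$ points of type $S$ in $S^1\times S^3$.

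The space of ordered configurations has fundamental group $\mathbb Z^{|a|+|b|}$, because the diagonals have codimension 4. This group is generated by two kinds of motion round the $S^1$ factor: that of a single point of type $S$, and that of one point of type $E$ accompanied by $j$ points of type $S$.

After a fibrewise isotopy we may therefore assume the following. All the points lie in a fixed ball $D$, except during finitely many open intervals $J\subset S^1$ with disjoint closures, of which there is at least one. During each $J$, one of the two kinds of group travels in a small ball $D'$, while the remaining points stay in a disjoint ball $D''\subset D$. Near the ends of $J$ the ball $D'$ also lies in $D$.

Consider the two parts of $M(E,\rho)$ swept out by $D'$ and $D''$ during $J$. They are fibrewise homeomorphic to
$$S^\circ\times J~,~~N_1^\circ\times J\qquad\text{or}\qquad L^\circ\times J~,~~N_2^\circ\times J~,$$
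by homeomorphisms which may be taken smooth near $S^3\times J$. For a simply connected 4-manifold $N$ we have
$$H^3(N^\circ\times J,S^3\times J;\mathbb Z/2)~=~0~.$$
By smoothing theory in dimension 5 [KS], the given smooth structure on each part is isotopic to the product structure, rel a neighbourhood of $S^3\times J$. The isotopy can be made small with respect to any positive continuous function, so it extends by the identity to the whole manifold. We may thus assume that $\theta$ is a smooth submersion over each $J$.

Shrink the intervals slightly, and let $J'$ be a closed complementary interval. The part of the manifold swept out by $D$ during $J'$ is a smooth cobordism with side $S^3\times J'$, and is topologically a product. Each end is $(N_1\#S)^\circ$ or $(N_2\#L)^\circ$. Attaching $D^4\times J'$ to the side gives a smooth $h$-cobordism from $N_1\#S$ to itself, which is a smooth product.

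In this simply connected 5-manifold the arc $0\times J'$ is isotopic to a vertical arc. By the uniqueness of tubular neighbourhoods and of collars, the product structure can be chosen so that its projection to $J'$ agrees with $\theta$ near $D^4\times J'$ and near the ends. Replace $\theta$ by this projection on the part swept out by $D$. Doing this for each $J'$ gives a smooth submersion to $S^1$ homotopic to $\theta$. ∎

By Freedman's classification [FQ] there are closed simply connected topological 4-manifolds $E_{odd}$ and $E_{spin}$, with zero Kirby–Siebenmann invariants and with the negative definite forms $-E_8\oplus\langle-1\rangle$ and $-E_8\oplus-E_8$ respectively. Let $\rho$ be the product of reflections in the two factors of $S$, isotoped to fix a ball. It acts on $H^2(S)$ by $-1$. Put
$$M_{odd}~=~M(E_{odd},\rho)~,\qquad M_{spin}~=~M(E_{spin},\mathrm{id})~.$$

For the obstruction we use a theorem of Baraglia [Ba, Theorem 1.1], which extends a phenomenon found by Friedman and Morgan [FrM] for rational surfaces. Suppose that a smooth bundle with closed oriented 4-dimensional fibre $N$ has a fibrewise spin$^c$ structure, with first Chern class $c$ on the fibre. If the bundle $H^+(N)$ of maximal positive subspaces has non-zero twisted Euler class, then $c^2\le\sigma(N)$. There is no restriction on $b_1(N)$.

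**Infinite Fan Theorem 6.4** *A primitive class $(a,b)$ of $M_{odd}$ is fibred if and only if $a\neq0$ and $|b|\ge2$. The set of classes of closed 1-forms without zeros on $M_{odd}$ has infinitely many components.*

*Proof.* By 6.2 we may assume that $ab\ne0$.

For $|b|\ge2$ apply 6.3 with $j=1$. The three topological manifolds there have zero Kirby–Siebenmann invariants and odd indefinite forms, except that the third is $(|b|-1)S$ when $|a|=1$. So we may take $L$, $N_1$, $N_2$ to be connected sums of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, with $N_2=(|b|-1)S$ in the exceptional case. Since $S\#\overline{\mathbb{CP}}{}^2\cong\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$, we have
$$N_1\#S~\cong~|b|\,\mathbb{CP}^2~\#~(9|a|+|b|)\,\overline{\mathbb{CP}}{}^2~\cong~N_2\#L~.$$
So $(a,b)$ is fibred.

Now let $|b|=1$, and suppose that there is a smooth fibration with fibre $N$. Both $N$ and the fibre of 6.2 are homotopy equivalent to the infinite cyclic cover, so they have the same intersection form and the same homological monodromy. Thus
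$$H^2(N)~=~H^2(E_{odd})^{|a|}\oplus H^2(S)~,\qquad b^+(N)~=~1~,\qquad\sigma(N)~=~-9|a|~.$$
The monodromy permutes the copies of $H^2(E_{odd})$ cyclically, and acts on $H^2(S)$ by $-1$. So $H^+(N)$ is the Möbius line bundle, whose Euler class is non-zero.

Let $c$ be the sum of the corresponding generators of the $|a|$ summands $\langle-1\rangle$. It is characteristic and invariant under the monodromy. As $H^2(N)$ is torsion-free, $c$ determines a spin$^c$ structure which is preserved up to isomorphism, and which therefore extends to a fibrewise one. Baraglia's theorem gives
$$-|a|~=~c^2~\le~\sigma(N)~=~-9|a|~,$$
a contradiction.

The classes of the closed 1-forms without zeros form a cone. It contains the rays through the points $(2k+1,2)$ and omits the rays through the points $(k,1)$, for $k\ge0$. These rays alternate, so there are infinitely many components. ∎

**Slope Theorem 6.5** *A primitive class $(a,b)$ of $M_{spin}$ is fibred if $|b|>3|a|>0$, and is not fibred if $|b|\le2|a|$. The fibred classes are exactly those with $|b|>3|a|>0$ if and only if the 11/8 conjecture is true.*

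*Proof.* The $K3$ surface is homeomorphic to $E_{spin}\#3S$. For $|b|>3|a|>0$ apply 6.3 with $j=3$ and
$$L~=~K3~,\qquad N_1~=~|a|K3\,\#\,(|b|-3|a|-1)S~,\qquad N_2~=~(|a|-1)K3\,\#\,(|b|-3|a|)S~.$$

Conversely, let $(a,b)$ be fibred, so that $ab\ne0$. A smooth fibre has fundamental group $\mathbb Z$ and the same intersection form as the fibre of 6.2. Surgery on a generating circle gives a simply connected smooth spin manifold with
$$b_2~=~16|a|+2|b|~,\qquad|\sigma|~=~16|a|~.$$
Furuta's inequality $b_2\ge\frac{10}8|\sigma|+2$ [Fu] gives $|b|>2|a|$. The 11/8 conjecture would give $|b|\ge3|a|$ for all fibred classes. Equality would then be impossible, since being fibred is an open condition.

Finally, suppose that $N$ is a counterexample to the 11/8 conjecture. By the theorems of Rokhlin, Donaldson and Freedman, $N$ with a suitable orientation is homeomorphic to $a_0E_{spin}\#b_0S$, where $b_0<3a_0$. Put
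$$a~=~2a_0+1~,\qquad b~=~3a-1~,\qquad k~=~2(3a_0-b_0-1)~\ge~0~.$$
The hypotheses of 6.3 hold with $j=3$ and
$$L~=~K3~,\qquad N_1~=~2N\,\#\,K3\,\#\,kS~,\qquad N_2~=~2N\,\#\,(k+1)S~.$$
So $(a,3a-1)$ is fibred, and it lies outside the set $|b|>3|a|>0$. ∎

**Remark 6.6** The Novikov homology of $M(E,\rho)$ vanishes for every real class $(a,b)$ with $ab\ne0$. This follows from the Mayer–Vietoris sequence, since it vanishes for $T^2\times S^3$ and for all the pieces removed and inserted. The Whitehead group of $\mathbb Z^2$ is zero. So the walls found in 6.4 and 6.5 inside the four quadrants are detected neither by the Novikov homology nor by the Whitehead torsion. By 5.1 there are no such walls in dimension 4.
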